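\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PD}{\mathit{PD}}
\renewcommand{\d}{\partial}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\title{Exotic unknotted 2-spheres in rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{57K45; 57K41; 57K43}
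\keywords{2-knots, rational surfaces, logarithmic transformations}

\begin{abstract}
We show that, for every $n \ge 3$, the rational surface $\CP \# n\CPb$ contains infinitely many smoothly inequivalent 2-spheres that bound locally flat 3-balls. The proof uses the real locus of an anti-symplectic involution, and a pair of symplectic forms on the logarithmic transform along a null-homologous Lagrangian torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, closed, simply-connected 4-manifold, and let $S \subset X$ be a smoothly embedded 2-sphere. We say that $S$ is \emph{smoothly unknotted} if it bounds a smoothly embedded 3-ball, and \emph{topologically unknotted} if it bounds a locally flat one. An \emph{exotic unknot} is a 2-sphere that is topologically but not smoothly unknotted. By Freedman and Quinn~\cite[Theorem~11.7A]{FQ}, a 2-sphere in $S^4$ is topologically unknotted if its complement has fundamental group $\Z$. Hence, the smooth unknotting conjecture for 2-knots says that $S^4$ contains no exotic unknot, and one can ask the same question about any $X$.

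Surgery on a topologically unknotted sphere $S$ gives a closed 4-manifold $Y$ with $\pi_1(Y) \cong \Z$ and with the intersection form of $X$. If $S$ is smoothly unknotted, then
\begin{equation}\label{eq:split}
Y \cong X \# (S^1 \times S^3).
\end{equation}
Fintushel and Stern~\cite{FSFake} found a 4-manifold with $\pi_1 \cong \Z$ and $b_2^+ = 4$ that splits off $S^1 \times S^3$ topologically but not smoothly, and this gives rise to an exotic unknot. Torres~\cite{Torres} obtained infinite families of exotic unknots in connected sums such as $2\CP \# 4\CPb$. For the analogous question about tori, see Hoffman and Sunukjian~\cite{HS}.

In these examples of spheres, a splitting as in equation~\eqref{eq:split} is ruled out by the gauge-theoretic invariants of $Y$ itself. The invariants used require $b_2^+(Y) - b_1(Y)$ to be odd, so $b_2^+(X)$ has to be even. This excludes all complex surfaces and symplectic 4-manifolds. To our knowledge, no exotic unknot was previously known in a simply-connected closed complex surface, or in any $X$ with $b_2^+(X) = 1$. Our main result settles the question for all but finitely many diffeomorphism types of rational surfaces:

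\begin{thm}\label{thm:main}
For every $n \ge 3$, there are infinitely many smoothly embedded 2-spheres in the standard $\CP \# n\CPb$ with the following properties:
\begin{enumerate}
\item Each of them bounds a locally flat 3-ball. In particular, they are all topologically isotopic.
\item None of them bounds a smoothly embedded 3-ball.
\item No diffeomorphism of $\CP \# n\CPb$ takes one of them to another.
\end{enumerate}
\end{thm}

We distinguish the spheres using the double covers of the surgered manifolds, for which we prove the following:

\begin{thm}\label{thm:manifolds}
For every $n \ge 3$, there are infinitely many pairwise non-diffeomorphic smooth 4-manifolds homeomorphic to $(S^1 \times S^3) \# \CP \# n\CPb$ whose connected double covers are symplectic. None of them has $S^1 \times S^3$ as a smooth connected summand.
\end{thm}

Note that the oriented manifolds in Theorem~\ref{thm:manifolds} have $\chi + \sigma = 2$, so they are not even almost complex. Our construction does not apply to $\CP \# n\CPb$ for $n \le 2$, to $S^2 \times S^2$, or to $S^4$.

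We now outline the proof. We start with a symplectic surface $\Sigma$ of genus two and square zero in a torus bundle over a torus, blown up twice. We remove a neighborhood of $\Sigma$, and close up the boundary $\Sigma \times S^1$ by folding it along a reflection of $\Sigma$. The crease is a torus $T$ in a closed 4-manifold $Q$. The double cover of $Q$ branched along $T$ is symplectic, and $T$ lifts to a Lagrangian torus. The main point is that the reflection can be chosen so that $\pi_1(Q \setminus T) \cong \Z$, while the Lagrangian framing of $T$ \emph{differs} from its null-homologous framing. A surgery on $T$ along a null-homologous slope then preserves the fundamental group of the complement, but typically has non-zero multiplicity with respect to the Lagrangian framing. We show that, in this situation, the double cover of the result has two symplectic forms whose Chern classes record the multiplicity.

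Several ingredients come from earlier work. The surface $\Sigma$ is a standard building block for small exotic 4-manifolds; see Akhmedov and Park~\cite{AP} and Baldridge and Kirk~\cite{BK}. The study of real loci as knotted surfaces goes back to Finashin, Kreck, and Viro~\cite{FKV}. Closing up a 4-manifold with an involution of its boundary, and detecting the result in a double cover, is a technique of Levine, Lidman, and Piccirillo~\cite{LLP, LP}. The construction closest to ours is due to Baykur~\cite{Baykur}, who obtained tori in $S^4$ with aspherical complements from real Lagrangian tori, and studied surgeries on them. For his tori, the two framings agree. The difference of the two framings was introduced as an invariant of Lagrangian tori by Fintushel and Stern~\cite{FSLagrangian}. In the topological category, we rely on the classification of Conway and Powell~\cite{CP}.

\subsection{Organization}
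Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:log}, we construct symplectic forms on logarithmic transforms. In Section~\ref{sec:fold}, we define the pair $(Q,T)$ and compute the fundamental group of the complement. We show that $T$ is topologically unknotted in Section~\ref{sec:top}, and identify the stabilization of $Q$ in Section~\ref{sec:dissolve}. Theorems~\ref{thm:main} and~\ref{thm:manifolds} are proved in Section~\ref{sec:proof}.

\section{Background on surgeries and knotted surfaces}\label{sec:background}

\subsection{Surgeries on circles and tori}\label{sec:surgeries}
Homotopic links of circles in an oriented 4-manifold are isotopic, and each component has two normal framings. Dragging an arc of a component once around a 2-sphere of odd self-intersection interchanges its two framings. Hence, in the presence of such a sphere, the result of surgery depends only on the free homotopy classes of the components. In particular, if $Q$ is simply-connected and has odd intersection form, then surgery on any framed circle in $Q$ yields $Q \# \CP \# \CPb$; see \cite[Section~5.2]{GS}.

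Suppose that $E$ is a compact, oriented 4-manifold with boundary $T^3$, and that $\nu \in H_1(\d E)$ is primitive. We write $E(\nu)$ for the manifold obtained by gluing $T^2 \times D^2$ to $E$ such that $\{\mathrm{pt}\} \times \d D^2$ represents $\nu$. Up to diffeomorphism, it depends only on $\pm\nu$. We call $T^2 \times \{0\}$ the \emph{core} of the filling. The following is the usual decomposition of a round handle; compare Baykur and Sunukjian~\cite{BS} and Larson~\cite{Larson}.

\begin{lem}\label{lem:round}
Suppose that $\mu$ and $\nu$ are part of a basis of $H_1(\d E)$. Then, for suitable framings, surgery on $E(\nu)$ along $\mu$ is diffeomorphic to surgery on $E(\mu)$ along $\nu$.
\end{lem}

\begin{proof}
Write $\d E = S^1 \times \d D^2 \times \d D^2$, where the second factor represents $\nu$ and the third represents $\mu$. Divide $S^1$ into two arcs $I_1$ and $I_2$, and consider
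\[
E \cup (I_1 \times D^2 \times \d D^2) \cup (I_2 \times \d D^2 \times D^2) \cup (\d I_1 \times D^2 \times D^2).
\]
This is obtained from $E(\nu) = E \cup (S^1 \times D^2 \times \d D^2)$ by replacing $(I_2 \times D^2) \times \d D^2$ with $\d(I_2 \times D^2) \times D^2$, which is a surgery along $\mu$. By symmetry, it is also obtained from $E(\mu)$ by a surgery along $\nu$.
\end{proof}

We will also need the following result of Pao~\cite{Pao} and Iwase~\cite{Iwase}; see also \cite{Larson}.

\begin{thm}\label{thm:Pao}
Let $E$ be the exterior of the unknotted torus in $S^4$. If the primitive class $\nu \in H_1(\d E)$ vanishes in $H_1(E)$, then $E(\nu)$ is the connected sum of $S^1 \times S^3$ and an $S^2$-bundle over $S^2$.
\end{thm}

\subsection{Surfaces with infinite cyclic knot group}
Let $\Lambda = \Z[z, z^{-1}]$. Suppose that $F$ is a closed, connected, oriented, locally flat surface of genus $g$ in a closed, oriented, simply-connected 4-manifold $X$, and that its exterior $E_F$ has fundamental group $\Z$. We write $\lambda_F$ for the Hermitian intersection form on $H_2(E_F;\Lambda)$, the second homology of the infinite cyclic cover.

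We recall some facts from \cite{CP}. The $\Lambda$-module $H_2(E_F;\Lambda)$ is free of rank $b_2(X) + 2g$, and any matrix for $\lambda_F$ presents
\begin{equation}\label{eq:presents}
H_1(\d E_F;\Lambda) \cong \left(\Lambda/(z-1)\right)^{2g}.
\end{equation}
If $F$ is the standard surface in a 4-ball in $X$, then $\lambda_F$ is the orthogonal sum of the intersection form of $X$, tensored with $\Lambda$, and $g$ copies of
\[
\cH = \begin{pmatrix} 0 & z-1 \\ z^{-1}-1 & 0 \end{pmatrix}.
\]

\begin{thm}[{\cite[Theorem~1.4]{CP}}]\label{thm:CP}
Let $F_0$, $F_1 \subset X$ be surfaces as above, of the same genus. If $\lambda_{F_0}$ and $\lambda_{F_1}$ are isometric, then there is an orientation-preserving homeomorphism of pairs $(X,F_0) \to (X,F_1)$.
\end{thm}

\subsection{Seiberg--Witten basic classes}\label{sec:SW}
Let $Z$ be a closed, connected, oriented, smooth 4-manifold with $b_2^+(Z) \ge 2$. We use the following properties of its Seiberg--Witten basic classes.
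\begin{itemize}
\item They form a finite subset of $H^2(Z)$, preserved by orientation-preserving diffeomorphisms. This set is empty if $Z$ is a connected sum of two manifolds with $b_2^+ > 0$; see \cite{Witten}.
\item If $\omega$ is a symplectic form on $Z$ inducing the orientation, then $c_1(\omega)$ is a basic class \cite{Taubes}.
\item If $c$ is a basic class of $Z$, then $c + \PD[e]$ is a basic class of $Z \# \CPb$, where $e$ is the exceptional sphere \cite{FSBlowup}.
\end{itemize}
Let $\Div(Z)$ be the largest divisibility, in $H^2(Z)/\mathrm{Tors}$, of a non-torsion difference of two basic classes. If there is no such difference, we set $\Div(Z) = 0$. This number is finite, and is an invariant of the oriented diffeomorphism type of $Z$.

\section{Logarithmic transformations along Lagrangian tori}\label{sec:log}

Let $L$ be a Lagrangian torus in a closed symplectic 4-manifold $(X,\omega)$, with exterior $X_0$. By Weinstein's theorem, $L$ has a neighborhood $T^2 \times D^2$ on which
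\[
\omega = \re(dw \wedge d\zeta),
\]
where $\zeta \in T^2 = \C/\Z[i]$, and $w$ ranges over a small disk in $\C$. The tori $T^2 \times \{w\}$ give the \emph{Lagrangian framing} of $L$. Every primitive class $\nu \in H_1(\d X_0)$ can be written as
\[
\nu = \pm(d \cdot \mu_L + c),
\]
where $\mu_L$ is the positive meridian in the $w$-plane, $c \in H_1(T^2) = \Z[i]$, and $d \ge 0$. We call $d$ the \emph{multiplicity} of $\nu$.

The next result is a variant of Gompf's perturbation of a homologically essential Lagrangian surface to a symplectic one \cite[Lemma~1.6]{Gompf}. In our case, $L$ will be null-homologous, and the perturbation only becomes possible after the surgery.

\begin{prop}\label{prop:log}
Suppose that the primitive class $\nu \in H_1(\d X_0)$ has multiplicity $d \ge 1$ and vanishes in $H_1(X_0)$. Let $Z = X_0(\nu)$, and let $C \subset Z$ be the core of the filling. Then $[C] \neq 0$ in $H_2(Z;\R)$, and $Z$ has symplectic forms $\omega_+$ and $\omega_-$, inducing the orientation of $X_0$, such that
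\[
c_1(\omega_+) - c_1(\omega_-) = \pm 2(d-1) \PD[C] \in H^2(Z;\R).
\]
\end{prop}

\begin{proof}
A null-homology of $\nu$ in $X_0$ and a normal disk of $C$ form a 2-cycle that intersects $C$ once. This proves the first claim.

We realize the filling by Kodaira's holomorphic logarithmic transformation; see \cite[Section~V.13]{BHPV}. Let $D \subset \C$ be a small closed disk about $0$, and set
\[
W = (T^2 \times D)/\Z_d, \quad \text{where the generator acts by} \quad (\xi, v) \mapsto \left(\xi - c/d,\, e^{2\pi i/d} v\right).
\]
Since $\nu$ is primitive, $c/d$ has order $d$ in $T^2$, so the action is free. The manifold $W$ is a trivial disk bundle over the torus $\{v = 0\}$. The formulas
\[
\zeta = \xi + \frac{c}{2\pi i} \log v, \qquad w = v^d
\]
identify $W \setminus \{v = 0\}$ with a deleted neighborhood of $L$, and send the circle $\{\xi\} \times \d D$ to a curve in the class $\pm\nu$. Hence $Z = (X \setminus L) \cup W$ and $C = \{v = 0\}$. Furthermore,
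\[
dw \wedge d\zeta = d \cdot v^{d-1}\, dv \wedge d\xi.
\]
So $\omega|_{X \setminus L}$ extends to a smooth, closed 2-form $\omega_0$ on $Z$. It satisfies $\omega_0^2 > 0$ away from $C$, and it is the real part of a holomorphic 2-form on $W$.

The flat K\"ahler form $\frac{i}{2}(d\xi \wedge d\bar{\xi} + dv \wedge d\bar{v})$ descends to a neighborhood of $W$. As $[C] \neq 0$, the restriction map $H^2(Z;\R) \to H^2(W;\R) \cong \R$ is onto. Consequently, there is a closed 2-form $\kappa$ on $Z$ that agrees with the flat K\"ahler form on $W$. For $\epsilon > 0$, we set
\[
\omega_\pm = \omega_0 \pm \epsilon \kappa.
\]
On $W$, we have $\omega_0 \wedge \kappa = 0$ since $\kappa$ has type $(1,1)$, and so $\omega_\pm^2 = \omega_0^2 + \epsilon^2 \kappa^2 > 0$. On the closure of $Z \setminus W$, the form $\omega_0$ is non-degenerate. Hence $\omega_+$ and $\omega_-$ are symplectic when $\epsilon$ is small.

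To compare their Chern classes, choose a metric on $Z$ that is the flat K\"ahler metric on $W$. If a 2-form has positive square, then its self-dual part is a nowhere vanishing section of the rank three bundle $\Lambda^+ Z$. The canonical bundle of the 2-form is isomorphic to the orthogonal complement of this section. Let $\rho \colon Z \to [0,1]$ be a function of $|v|$ that is supported in the interior of $W$ and equals $1$ near $C$. For $\epsilon$ small, $\omega_\pm$ is linearly homotopic to $\omega_0 \pm \epsilon\rho\kappa$ through forms of positive square. The latter two forms agree outside $W$.

Let $G \subset Z$ be a closed, oriented surface that meets $W$ in disks of the form $\{\xi\} \times D$. Over such a disk, we use $\kappa$ and $dv \wedge d\xi$ to identify $\Lambda^+ Z$ with $\R \oplus \C$. Our two sections become
\[
v \mapsto \left(\pm \epsilon \rho(|v|),\; d \cdot v^{d-1}\right).
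\]
After normalizing, one of them takes values in the northern hemisphere of $S^2$, and the other one in the southern hemisphere. On $\d D$, they agree and wind $d-1$ times around the equator. So they glue to a map $S^2 \to S^2$ of degree $\pm(d-1)$. As $TS^2$ has Euler number $2$, this disk contributes $\pm 2(d-1)$ to the difference of the Euler numbers of the two orthogonal complements over $G$, with sign determined by the sign of the corresponding point of $G \cap C$. Summing over the disks gives the formula.
\end{proof}

\section{Folding the exterior of a genus two surface}\label{sec:fold}

In this section, we construct the pair $(Q,T)$ and its branched double cover.

\subsection{The symplectic building block}\label{sec:block}
Let $A = H_1(T^2)$, with basis $a$, $b$ such that $a \cdot b = 1$. Define $\varphi \in \mathit{SL}(A)$ by
\[
\varphi(a) = b, \qquad \varphi(b) = b - a.
\]
We will use two properties of $\varphi$: the elements $a$ and $\varphi(a)$ generate $A$, and $\varphi - \id$ is an automorphism of $A$.

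Let $N$ be the torus bundle over the circle with linear monodromy $\varphi$, and set $M_0 = S^1 \times N$. Then $M_0$ is a torus bundle over a torus $B$, which we identify with the zero section. We have
\[
\pi := \pi_1(M_0) = A \rtimes \langle s, t \rangle,
\]
where $s$ and $t$ form a basis of $\pi_1(B)$, the element $s$ is the $S^1$ factor and acts trivially on $A$, and $t$ acts by $\varphi$. In particular, $[t,A] = A$, and $s$, $t$ form a basis of $H_1(M_0)$. We orient $B$ such that $s \cdot t = 1$.

The sum of the area forms of the fiber and the base is a symplectic form on $M_0$. The section $B$ and the fiber over a point $o \in B$ are symplectic tori of square zero that meet once, positively and orthogonally. Smoothing their intersection gives a symplectic surface of genus two and square two. There is a small disk $D_o \subset B$ about $o$ such that this surface is the union of two one-holed tori: the closure $B^\circ$ of $B \setminus D_o$, and a surface $F^\circ$ that lies over $D_o$. We blow up two points $q_1$ and $q_2$ in the interior of $B^\circ$, and obtain a symplectic manifold
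\[
M = M_0 \# 2\CPb
\]
with exceptional spheres $e_1$ and $e_2$. The proper transform $\Sigma = F^\circ \cup B^\circ$ is a symplectic surface of square zero. The classes $a$, $b \in H_1(F^\circ)$ and $s$, $t \in H_1(B^\circ)$ form a symplectic basis of $H_1(\Sigma)$. We write $\pr \colon M \to B$ for the projection, and $F_q = \pr^{-1}(q)$. If $q$ is an interior point of $B^\circ$ other than $q_1$ and $q_2$, then $F_q$ is a torus that meets $\Sigma$ transversely in the single point $q$.

Let $V$ be the exterior of $\Sigma$ in $M$, with $\d V = \Sigma \times S^1$, and let $m = \{\mathrm{pt}\} \times S^1$ be the meridian. Then $m$ bounds the disk $e_1 \cap V$, so $\pi_1(V) \cong \pi$. Furthermore, $\chi(V) = 4$.

\subsection{The reflection}\label{sec:reflection}
Take two copies $T_1$ and $T_2$ of $\R^2/\Z^2$, each equipped with the reflection that interchanges the coordinates. Its fixed set is the diagonal, and its quotient is a M\"obius band. The equivariant connected sum of $T_1$ and $T_2$ at the origins is a genus two surface $\Sigma'$ with an orientation-reversing involution $r$, whose fixed set is a single circle $\gamma$.

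Let $x_i$ and $y_i$ be the horizontal and vertical classes in $T_i$, so $x_i \cdot y_i = 1$. After possibly changing the signs of both $x_2$ and $y_2$, we have
\[
r_*(x_i) = y_i, \qquad r_*(y_i) = x_i, \qquad [\gamma] = x_1 + y_1 + x_2 + y_2.
\]
In particular, $\gamma$ is non-separating, and
\begin{equation}\label{eq:dot-gamma}
(\alpha_1 x_1 + \beta_1 y_1 + \alpha_2 x_2 + \beta_2 y_2) \cdot [\gamma] = (\alpha_1 + \alpha_2) - (\beta_1 + \beta_2).
\end{equation}
The quotient $P = \Sigma'/r$ is the boundary connected sum of two M\"obius bands. The group $\pi_1(P)$ is freely generated by their cores $u_1$ and $u_2$, which we orient such that both $x_i$ and $y_i$ project to the homology class of $u_i$. The surface $\Sigma' \setminus \gamma$ is the orientation double cover of the interior of $P$.

Choose a vertical circle in each $T_i$, away from the origin. Each of them meets $\gamma$ once. Let $\gamma_0$ be one of the two arcs of $\gamma$ that connect these two points, and let $a'$ be the band sum of the two circles along $\gamma_0$. Then $a'$ is disjoint from $\gamma$. By equation~\eqref{eq:dot-gamma}, we can orient it such that $[a'] = y_2 - y_1$. The curve $a'$ meets the connected sum circle in two points, so its image in $P$ is conjugate to a product of a power of $u_2$ and a power of $u_1$. Considering its homology class, we see that
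\begin{equation}\label{eq:a-in-P}
a' \text{ projects to the conjugacy class of } u_2 u_1^{-1} \in \pi_1(P).
\end{equation}
Let $b'$ be a horizontal circle in $T_1$ that misses the origin and $\gamma_0$, with $[b'] = x_1$. It intersects each of $a'$ and $\gamma$ once, and $a' \cdot b' = 1$.

A regular neighborhood of $a' \cup b'$ is a one-holed torus. Its complement is a one-holed torus whose first homology has symplectic basis $-y_2$, $x_1 + x_2$. Hence, there is an orientation-preserving diffeomorphism $\Sigma' \to \Sigma$ that takes these two subsurfaces to $F^\circ$ and $B^\circ$, respectively, and under which
\begin{equation}\label{eq:dictionary}
a = y_2 - y_1, \qquad b = x_1, \qquad s = -y_2, \qquad t = x_1 + x_2.
\end{equation}
From now on, we identify $\Sigma'$ with $\Sigma$. We record that
\begin{equation}\label{eq:classes}
[\gamma] = t - 2s - a, \qquad r_*(a) = t - 2b.
\end{equation}
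Furthermore, $\gamma \cap B^\circ$ is a single arc, and $F^\circ \setminus \gamma$ is connected.

\subsection{The fold and its double cover}\label{sec:cover}
Let
\[
X = V_- \cup \left(\Sigma \times [-1,1] \times S^1\right) \cup V_+,
\]
where $V_\pm$ are copies of $V$. We glue $\d V_+$ to $\Sigma \times \{1\} \times S^1$ using the identity, and $\d V_-$ to $\Sigma \times \{-1\} \times S^1$ using $r \times \id_{S^1}$. There is an orientation-preserving involution $\tau$ of $X$ that interchanges $V_+$ and $V_-$ by the identity of $V$, and is given on the middle piece by
\[
\tau(p, u, \theta) = (r(p), -u, \theta).
\]
Its fixed set is the torus $L = \gamma \times \{0\} \times S^1$. We set $Q = X/\tau$, and let $T \subset Q$ be the image of $L$. Then $Q$ is a smooth, closed, oriented 4-manifold with $\chi(Q) = 4$, and
\begin{equation}\label{eq:Q}
Q = V \cup (H \times S^1), \quad \text{where} \quad H = (\Sigma \times [0,1]) / (p,0) \sim (r(p),0).
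\end{equation}
The 3-manifold $H$ is diffeomorphic to the orientable interval bundle over $P$, so it is a handlebody of genus two.

We write $E$ for the exterior of $T$ in $Q$, and $X_0$ for the exterior of $L$ in $X$, which is a connected double cover of $E$. The group $H_1(\d E)$ has a basis consisting of a meridian $\mu$ of $T$, and the push-offs of the two factors of $T = \gamma \times S^1$ in the positive $u$-direction. We denote these push-offs by $\gamma$ and $m$, as they are isotopic in $E$ to the curves in $\d V$ with the same names. The covering map identifies $H_1(\d X_0)$ with the subgroup spanned by $2\mu$, $\gamma$, and $m$, where $2\mu$ is a meridian of $L$.

\begin{lem}\label{lem:symplectic}
The manifold $X$ has a symplectic form, inducing the orientation of $V_+$, such that $L$ is Lagrangian, and $\gamma$ and $m$ are push-offs in the Lagrangian framing.
\end{lem}

\begin{proof}
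This is an instance of the symplectic sum \cite{Gompf}. Let $\omega_M$ be the symplectic form on $M$, and let $\omega_\Sigma$ be its restriction to $\Sigma$. By Moser's theorem, we can assume that $r^*\omega_\Sigma = -\omega_\Sigma$ after conjugating $r$ by a diffeomorphism isotopic to the identity. This does not change the pair $(X,L)$ or the push-offs, up to diffeomorphism. By the symplectic neighborhood theorem, we can also assume that $\omega_M = \omega_\Sigma + \delta\, du \wedge d\theta$ near $\d V$, for some $\delta > 0$. The same formula defines a symplectic form on $\Sigma \times [-1,1] \times S^1$, whose sign is reversed by $\tau$. It therefore extends by $\omega_M$ on $V_+$ and by $-\omega_M$ on $V_-$.

Near $L$, this form is the product of area forms on annular neighborhoods of $\gamma \subset \Sigma$ and $\{0\} \times S^1 \subset [-1,1] \times S^1$. Hence $L$ is Lagrangian, and its Lagrangian framing is the product framing.
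\end{proof}

\subsection{The fundamental group}
Fix a point $q$ in the interior of the arc $\gamma \cap B^\circ$, different from $q_1$ and $q_2$. We can assume that $F_q$ and the nearby fibers meet the tubular neighborhood of $\Sigma$ in normal disks. Let $\Delta$ be the intersection of $E$ with
\[
(F_q \cap V) \cup \left(\{q\} \times [0,1] \times S^1\right) \subset Q.
\]
This is a properly embedded one-holed torus in $E$, with boundary $m$. We compute the fundamental group of its complement, since we will need this in Section~\ref{sec:top}.

\begin{prop}\label{prop:pi1}
The groups $\pi_1(E \setminus \Delta)$ and $\pi_1(E)$ are infinite cyclic and generated by $\mu$, and $Q$ is simply-connected. For a suitable orientation of $\mu$, we have
\begin{equation}\label{eq:defect}
\gamma = -4\mu \quad \text{and} \quad m = 0 \quad \text{in } H_1(E).
\end{equation}
\end{prop}

\begin{proof}
The meridian $m$ bounds a disk in $V \setminus F_q$, so
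\[
\pi' := \pi_1(V \setminus F_q) \cong \pi_1(M \setminus F_q) \cong A \rtimes \pi_1(B \setminus \{q\}).
\]
The abelianization of $\pi'$ is freely generated by $s$ and $t$.

We first claim that the map $j \colon \pi_1(\Sigma \setminus \gamma) \to \pi'$ is onto. The complement of the arc $\gamma \cap B^\circ$ in $B$ includes into $B \setminus \{q\}$ as a homotopy equivalence. So every loop in $B \setminus \{q\}$ is homotopic to a concatenation of paths in $B^\circ \setminus \gamma$ and paths across $D_o$. Since $F^\circ \setminus \gamma$ is connected, each path of the second kind is homotopic, relative to its endpoints, to the projection of a path in $F^\circ \setminus \gamma$. Hence, the image of $j$ surjects onto $\pi'/A$. The curve $a'$ lies in $\Sigma \setminus \gamma$, so the image of $j$ contains a conjugate of $a \in A$. As $A$ is abelian, the image then contains all conjugates of $a$. These generate $A$, and the claim follows.

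Let $\Gamma = \pi_1(E \setminus \Delta)$. Using equation~\eqref{eq:Q}, we can write $E \setminus \Delta$, up to homotopy equivalence, as the union of $V \setminus F_q$ and the product of $S^1$ with the mapping cylinder of the covering $\Sigma \setminus \gamma \to P \setminus \d P$. These two pieces intersect in $(\Sigma \setminus \gamma) \times S^1$. Since $m$ is trivial in $\pi'$, van Kampen's theorem shows that $\Gamma$ is the pushout of
\[
\pi' \xleftarrow{\;j\;} \pi_1(\Sigma \setminus \gamma) \longrightarrow \pi_1(P).
\]
By the claim, $\Gamma$ is a quotient of $\pi_1(P)$. The image $\Gamma_0$ of $\pi'$ in $\Gamma$ is the image of the index two subgroup $\pi_1(\Sigma \setminus \gamma)$. In particular, $\Gamma_0$ is normal, $\Gamma$ is generated by $\Gamma_0$ and $u_1$, and $u_1^2 \in \Gamma_0$.

Let $\bar{A}$ be the image of $A$ in $\Gamma$. Both $\bar{A}$ and $u_1 \bar{A} u_1^{-1}$ are abelian normal subgroups of $\Gamma_0$, so their product
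\[
J = \bar{A} \cdot u_1 \bar{A} u_1^{-1}
\]
is nilpotent, by Fitting's theorem. Furthermore, $J$ is normal in $\Gamma$. By equation~\eqref{eq:a-in-P}, it contains $u_2 u_1^{-1}$, so $\Gamma/J$ is cyclic. The curves $a'$ and $r(a')$ have the same projection to $P$, and hence $r(a')$ is trivial in $\Gamma/J$. On the other hand, by equation~\eqref{eq:classes}, the curve $r(a')$ represents $t$ in the abelianization of $\pi'$. It follows that $J$ contains the image of any lift of $t$ to $\pi'$. Since $[t,A] = A$, we obtain that
\[
\bar{A} \subset [J, \bar{A}].
\]
As $J$ is nilpotent, this forces $\bar{A} = 1$. Hence $J = 1$, and $\Gamma$ is cyclic.

Next, we define a homomorphism $\psi \colon \pi_1(E) \to \Z$. The group $\pi_1(E)$ is the pushout of the same diagram, with $\pi$ in place of $\pi'$. On $\pi$, we set $\psi(s) = 2$ and $\psi(t) = 0$. On $\pi_1(P)$, we set $\psi(u_1) = \psi(u_2) = -1$. To see that these are compatible, note that the first map sends $x_i$ to $0$ and $y_i$ to $-2$, by equation~\eqref{eq:dictionary}. So, on a loop in $\Sigma \setminus \gamma$ with homology class $\sum_i (\alpha_i x_i + \beta_i y_i)$, the two maps take the values
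\[
-2(\beta_1 + \beta_2) \quad \text{and} \quad -(\alpha_1 + \alpha_2 + \beta_1 + \beta_2).
\]
These agree by equation~\eqref{eq:dot-gamma}. The maps $\Gamma \to \pi_1(E) \xrightarrow{\psi} \Z$ are both onto and $\Gamma$ is cyclic, so they are isomorphisms.

By equation~\eqref{eq:Q} and the Mayer--Vietoris sequence, $H_1(Q)$ is the quotient of $H_1(P)$ by the images $u_2 - u_1$ and $u_1$ of $a$ and $b$. Hence $H_1(Q) = 0$. As $\pi_1(Q)$ is the quotient of $\pi_1(E) \cong \Z$ by $\mu$, we conclude that $\mu$ is a generator and $\pi_1(Q) = 1$. We orient $\mu$ such that $\psi(\mu) = 1$. Finally, $\psi(m) = 0$, and $\psi(\gamma) = \psi(t - 2s - a) = -4$.
\end{proof}

\section{The equivariant intersection form}\label{sec:top}

In this section, we show that the torus $T$ is topologically standard.

\begin{prop}\label{prop:top}
The intersection form of $Q$ is $\langle -1 \rangle \oplus \langle -1 \rangle$, and
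\[
\lambda_T \cong \langle -1 \rangle \oplus \langle -1 \rangle \oplus \cH.
\]
Consequently, $E$ is homeomorphic to the exterior of an unknotted torus in a 4-ball in $Q$.
\end{prop}

\begin{proof}
For $i \in \{1,2\}$, choose a point $q_i' \in B^\circ$ close to $q_i$. Each of $F_{q_i'}$ and $e_i$ meets $\Sigma$ once, positively. We tube $F_{q_i'}$ to $-e_i$ along a short arc in $\Sigma$, and obtain a torus $G_i \subset V$ of square $-1$. The tori $G_1$ and $G_2$ are disjoint from each other and from $\Delta$. Since $Q$ is simply-connected and $\chi(Q) = 4$, they form a basis of $H_2(Q)$. This proves the first claim.

Let $\Delta'$ be the parallel copy of $\Delta$ obtained by moving $q$ slightly along $\gamma$. We view $\d E$ as the product of the circle $m$ and the torus spanned by $\gamma$ and $\mu$. Then $\d\Delta$ and $\d\Delta'$ lie over two nearby points of this torus. We connect these points by an embedded straight arc that goes once around the $\mu$-direction. The union of $\Delta$, $-\Delta'$, and the annulus over this arc is a closed, oriented, embedded surface $\Theta$ of genus two, which we push into the interior of $E$. It is disjoint from $G_1$ and $G_2$. By translating the arc slightly in the $\gamma$-direction, we see that $\Theta$ is also disjoint from a parallel copy of itself.

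The first homology groups of $G_1$, $G_2$, $\Delta$, and $\Theta$ are generated by curves that lie in fibers of $\pr$, and $\psi$ vanishes on such curves. Hence, these four surfaces lift to the infinite cyclic cover of $E$. We fix lifts, and denote them by the same letters. As the surfaces are embedded, distinct translates of a lift are disjoint, and so
\[
\lambda_T(G_i,G_j) = -\delta_{ij}, \qquad \lambda_T(G_i,\Theta) = 0, \qquad \lambda_T(\Theta,\Theta) = 0.
\]

Consider the exact sequence
\[
H_2(E;\Lambda) \to H_2(E, E \setminus \Delta;\Lambda) \to H_1(E \setminus \Delta;\Lambda).
\]
By the Thom isomorphism, the middle term is $\Lambda$, and the first map is the equivariant intersection number with $\Delta$. The last term vanishes by Proposition~\ref{prop:pi1}. So there is a class $D \in H_2(E;\Lambda)$ whose equivariant intersection number with $\Delta$ is $1$. The image of $\Theta$ in $H_2(E,\d E;\Lambda)$ is a unit multiple of $(z-1)\Delta$. Hence, after multiplying $D$ by a unit, we have
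\[
\lambda_T(\Theta, D) = z - 1.
\]
By adding multiples of $G_1$ and $G_2$, we can further arrange that $D$ is orthogonal to both of them.

The image of $D$ in $H_2(Q)$ is then zero, so the symmetric Laurent polynomial $\lambda_T(D,D)$ vanishes at $z = 1$. It is therefore an integral linear combination of the polynomials $(z^l - 1) + (z^{-l} - 1)$, and so
\[
\lambda_T(D,D) = f \cdot (z-1) + \bar{f} \cdot (z^{-1} - 1)
\]
for some $f \in \Lambda$. Taking $\lambda_T$ to be linear in the first variable, and replacing $D$ with $D - f\Theta$, we obtain $\lambda_T(D,D) = 0$.

The Gram matrix of $G_1$, $G_2$, $\Theta$, $D$ is now $\langle -1 \rangle \oplus \langle -1 \rangle \oplus \cH$, whose determinant is a unit multiple of $(z-1)^2$. The module $H_2(E;\Lambda)$ is free of rank four, and the determinant of $\lambda_T$ is also a unit multiple of $(z-1)^2$, by equation~\eqref{eq:presents}. Hence, the matrix that expresses our four classes in terms of a basis has unit determinant, and they form a basis.

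The last statement follows from Theorem~\ref{thm:CP}, together with the uniqueness of normal bundles of locally flat surfaces \cite[Section~9.3]{FQ}.
\end{proof}

\section{Identifying the stabilized manifold}\label{sec:dissolve}

We do not need to determine the diffeomorphism type of $Q$, only that of its stabilization. We first consider surgeries on $M$.

\begin{lem}\label{lem:two-circles}
Surgery on any two disjoint framed circles in $M$ that form a basis of $H_1(M)$ yields $\CP \# 3\CPb$.
\end{lem}

\begin{proof}
Since $M$ contains a sphere of square $-1$, the result depends only on the conjugacy classes of the elements $g_1$, $g_2 \in \pi$ represented by the circles. We view the surgeries as attaching two 5-dimensional 2-handles to $M \times [0,1]$. By reorienting, reordering, and sliding these handles, we can invert the $g_i$, interchange them, or multiply one by a conjugate of the other, without changing the result.

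Using these moves, we first arrange that $g_1$ and $g_2$ map to $s$ and $t$ in $H_1(M) = \pi/A$. As $\varphi - \id$ is invertible, every element of the coset $tA$ is conjugate to $t$, so we can assume that $g_2 = t$. The normal closure of $t$ contains $[t,A] = A$, so we can further assume that $g_1 = s$.

Hence, it suffices to show that surgery on $M_0 = S^1 \times N$ along $S^1 \times \{\mathrm{pt}\}$, with the product framing, and along $t$ gives an $S^2$-bundle over $S^2$. Let $N^\circ$ be the complement of an open ball in $N$. The first surgery gives $\d(D^2 \times N^\circ)$. So the final result is the boundary of the 5-manifold obtained from $D^2 \times N^\circ$ by attaching a 2-handle along $t$. This 5-manifold has one 0-handle, three 1-handles, and four 2-handles, corresponding to a presentation
\[
\left\langle\, a, b, t \;\middle|\; t,\ [a,b],\ t a t^{-1} w_a^{-1},\ t b t^{-1} w_b^{-1} \,\right\rangle,
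\]
where $w_a$ and $w_b$ are words in $a$ and $b$ that abelianize to $\varphi(a)$ and $\varphi(b)$. The attaching circles lie in a 4-manifold, so they are determined up to isotopy by the relators.

We cancel the generator $t$ against the first relator. After slides over $[a,b]$, the last two relators become $ab^{-1}$ and $a$, and these cancel the remaining two 1-handles. What is left is a 5-ball with a single 2-handle. This is a $D^3$-bundle over $S^2$, and the result follows.
\end{proof}

\begin{prop}\label{prop:dissolve}
Surgery on any framed circle in $Q$ yields $\CP \# 3\CPb$.
\end{prop}

\begin{proof}
By Propositions~\ref{prop:pi1} and~\ref{prop:top}, the manifold $Q$ is simply-connected and has odd intersection form. So it suffices to prove the statement for one framed circle.

We attach $H \times D^2$ to $M \times [0,1]$ by identifying $\d H \times D^2$ with the tubular neighborhood $\Sigma \times D^2$ in $M \times \{1\}$. By equation~\eqref{eq:Q}, this gives a cobordism from $M$ to $Q$. The handlebody $H$ is obtained from a collar of $\Sigma$ by attaching two 2-handles and one 3-handle. Taking the product with $D^2$, we see that the cobordism consists of two 2-handles and one 3-handle. The level between the 2-handles and the 3-handle is obtained from $Q$ by surgery on one circle, and from $M$ by surgery on two circles. This level is simply-connected, so the latter two circles generate $H_1(M) \cong \Z^2$. Now apply Lemma~\ref{lem:two-circles}.
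\end{proof}

\section{Exotic unknots and their surgeries}\label{sec:proof}

For $k \ge 1$, consider the class
\[
\nu_k = 4k\mu + k\gamma + m \in H_1(\d E),
\]
and let $Y_k = E(\nu_k)$. Note that $\mu$, $\gamma$, $\nu_k$ is a basis of $H_1(\d E)$. By Proposition~\ref{prop:pi1}, the class $\nu_k$ is trivial in $\pi_1(E)$, so $\pi_1(Y_k) \cong \Z$ is generated by $\mu$. As $Y_k$ is obtained from $Q = E(\mu)$ by a torus surgery, $\chi(Y_k) = 4$ and $\sigma(Y_k) = -2$. We write $\tilde{Y}_k$ for the unique connected double cover of $Y_k$.

\begin{prop}\label{prop:cover}
The manifold $\tilde{Y}_k$ is symplectic, and satisfies $b_2^+(\tilde{Y}_k) = 2$ and $\Div(\tilde{Y}_k) \ge 4k - 2$.
\end{prop}

\begin{proof}
We have $\chi(\tilde{Y}_k) = 8$, $\sigma(\tilde{Y}_k) = -4$, and $b_1(\tilde{Y}_k) = 1$, so $b_2^+(\tilde{Y}_k) = 2$. The covering restricts to $X_0 \to E$, and hence $\tilde{Y}_k = X_0(\nu_k)$, where we view
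\[
\nu_k = 2k \cdot (2\mu) + k\gamma + m
\]
as a primitive element of $H_1(\d X_0)$. By Lemma~\ref{lem:symplectic}, it has multiplicity $2k$ with respect to the Lagrangian framing of $L$. It is trivial in $\pi_1(X_0)$, since this group injects into $\pi_1(E)$. So Proposition~\ref{prop:log} gives two symplectic forms on $\tilde{Y}_k$ whose first Chern classes differ, modulo torsion, by $2(2k-1)$ times a non-torsion integral class. Both Chern classes are basic classes by Taubes' theorem.
\end{proof}

By Lemma~\ref{lem:round}, surgery on $Y_k$ along $\mu$, with a suitable framing, is diffeomorphic to a surgery on $Q$ along a circle. By Proposition~\ref{prop:dissolve}, this is $\CP \# 3\CPb$. We let
\[
S_k \subset \CP \# 3\CPb
\]
be the belt sphere of the surgery on $Y_k$. Its exterior is the exterior of the circle $\mu$ in $Y_k$, so it has fundamental group $\Z$. Surgery on $S_k$ recovers $Y_k$.

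\begin{prop}\label{prop:unknotted}
The sphere $S_k$ is topologically unknotted.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:top}, the manifold $E$ is homeomorphic to the connected sum of $Q$ and the exterior of the unknotted torus in $S^4$. Any such homeomorphism takes $\nu_k$ to a primitive class in the boundary that is null-homologous in the exterior. By Theorem~\ref{thm:Pao}, it follows that $Y_k$ is homeomorphic to the connected sum of $S^1 \times S^3$ and a simply-connected manifold. So the intersection form on $H_2(Y_k;\Lambda)$ is obtained by tensoring the ordinary intersection form of $Y_k$ with $\Lambda$. The ordinary form is that of $\CP \# 3\CPb$, since it is unchanged by surgery on a generator of $H_1(Y_k)$.

By excision, $H_2(Y_k, E_{S_k};\Lambda) = 0$ and $H_3(Y_k, E_{S_k};\Lambda) \cong \Lambda/(z-1)$. Hence, the map $H_2(E_{S_k};\Lambda) \to H_2(Y_k;\Lambda)$ is onto and has torsion kernel. Its domain is free, so it is an isometry. Thus $\lambda_{S_k}$ is isometric to the form of the standard 2-sphere. By Theorem~\ref{thm:CP}, a homeomorphism of $\CP \# 3\CPb$ takes $S_k$ to the standard 2-sphere, and so $S_k$ bounds a locally flat 3-ball.
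\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:manifolds}]
Fix $n \ge 3$, and write $R_n = \CP \# n\CPb$. By blowing up $n-3$ points in the complement of $S_k$ and of a locally flat 3-ball that it bounds, we view $S_k$ as a topologically unknotted sphere in $R_n$. Any two locally flat 3-balls in a connected 4-manifold are ambiently isotopic, so the $S_k$ are all topologically isotopic.

Surgery on $S_k \subset R_n$ gives
\[
Y_{k,n} = Y_k \# (n-3)\CPb,
\]
which is therefore homeomorphic to $(S^1 \times S^3) \# R_n$. Its connected double cover is
\[
\tilde{Y}_{k,n} = \tilde{Y}_k \# (2n-6)\CPb.
\]
By Proposition~\ref{prop:cover} and the blow-up formula, this is a symplectic manifold with $b_2^+ = 2$, and
\begin{equation}\label{eq:div}
\Div(\tilde{Y}_{k,n}) \ge 4k - 2.
\end{equation}

Suppose that $Y_{k,n}$ were diffeomorphic to $(S^1 \times S^3) \# Z$ for some $Z$. Then $Z$ would be simply-connected with $b_2^+(Z) = 1$, and $\tilde{Y}_{k,n}$ would be diffeomorphic to $(S^1 \times S^3) \# Z \# Z$. The latter has no basic classes, which contradicts Taubes' theorem. In particular, by equation~\eqref{eq:split}, none of the $S_k$ is smoothly unknotted.

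Finally, a diffeomorphism of pairs $(R_n,S_k) \to (R_n,S_l)$ induces a diffeomorphism $Y_{k,n} \to Y_{l,n}$, as the result of surgery on a 2-sphere is independent of the normal framing. Any diffeomorphism $Y_{k,n} \to Y_{l,n}$ preserves the orientation, since the signature is non-zero, and it lifts to the double covers. As $\Div$ is finite, inequality~\eqref{eq:div} shows that each diffeomorphism type occurs among the $Y_{k,n}$ for only finitely many $k$. After passing to a subsequence, the manifolds $Y_{k,n}$ are pairwise non-diffeomorphic, and hence so are the pairs $(R_n,S_k)$.
\end{proof}

\end{document}
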